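\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hf}{\tfrac12}
\newcommand{\fp}{\operatorname{f.p.}\!\int}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Exact marginality with parallel spinors]{Exact marginality for $N=1$
superconformal field theories with parallel spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Marginal deformations are studied for unitary $N=(1,1)$ superconformal field
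theories with discrete spectrum which have a holomorphic and an
antiholomorphic Ramond ground state and no free fermions. The marginal fields
which survive the chiral GSO projections are shown to be exactly marginal,
simultaneously and to all orders in conformal perturbation theory. No $U(1)$
symmetry, rationality or large volume limit is assumed. An analytic argument
gives first order deformations over any Artin ring, and an algebraic argument
with Ramond ground states shows that they can be iterated. The
unobstructedness predicted by Shatashvili and Vafa for theories of $G_2$ and
$\mathrm{Spin}(7)$ holonomy follows, at the level of formal power series.
Modular invariance in every genus is shown to persist along the deformation.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the marginal deformations of an $N=(1,1)$
superconformal field theory with parallel spinors are unobstructed. By the
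change of variables formulas of Barron \cite{B}, the Neveu-Schwarz operators of
an $N=1$ vertex operator superalgebra implement the superconformal changes of
coordinates on the worldsheet. Supersymmetric sigma models carry a holomorphic
and an antiholomorphic copy of this structure. They are expected to come in
families, of which only special members, such as orbifolds and Gepner models,
are known explicitly. To move away from such a member one inserts integrals of
a marginal field into its correlation functions. These integrals diverge, and
cutting them off destroys covariance under changes of variables. The problem is
whether the Neveu-Schwarz operators can be corrected, at every order, so that
covariance is restored. In general they cannot. Shatashvili and Vafa \cite{SV}
predicted that they can for theories of holonomy $G_2$ and $\mathrm{Spin}(7)$.
We prove this, and find that the property responsible for it is the presence of
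one holomorphic and one antiholomorphic Ramond ground state. These states play
the role of a parallel spinor, and our main result, Theorem \ref{main}, is the
counterpart in conformal field theory of the unobstructedness theorems of
Bogomolov, Tian and Todorov for Calabi-Yau manifolds and of Joyce for manifolds
of exceptional holonomy (see \cite{J}). The families we construct are formal
power series in the couplings. We do not prove that these series converge.

The plan of the paper is the following. In Section \ref{prelim}, we fix
conventions for the Neveu-Schwarz and Ramond sectors, and describe the
functions and the regularized integrals which occur in perturbation theory. In
Section \ref{theories}, we define $N=(1,1)$ theories over an Artin ring and
say what it means for a theory to have parallel spinors.

Section \ref{results} contains the statements, whose proofs are postponed to
the next two sections. In Section \ref{first-order}, we give formulas for the
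first order deformation of a theory and of its Neveu-Schwarz and Ramond
operators. They hold over an arbitrary Artin ring, and so they can be applied
repeatedly for as long as the perturbing field acquires no anomalous dimension.
In Section \ref{all-orders}, we state that in the presence of parallel spinors
it never does.

Section \ref{analytic} is the analytic part of the proof. Its main point is
that regularized integration commutes with the operator product expansion.
Section \ref{algebraic} is the algebraic part. Multiplication by the two
spinors embeds the marginal fields into the Ramond-Ramond ground states. The
variation of either supercharge is an anticommutator with the other one, so
these ground states keep their energy. Hence the marginal fields keep their
weight, and the spinors in turn remain parallel at the next order.

In Section \ref{holonomy}, we apply the theorem to theories of exceptional
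holonomy. In Section \ref{genus}, we extend the deformation to Riemann surfaces
of every genus.

For $N=(2,2)$ theories, exact marginality goes back to an argument of Dixon
\cite{D} which rests on the $U(1)$ currents. Shatashvili and Vafa adapted it
heuristically to exceptional holonomy, with a Coulomb gas in place of the
missing current; see also \cite{dBNS}. Becker, Robbins and Witten \cite{BRW}
treated the different problem of the expansion around infinite volume. We know
of no earlier proof in the $N=1$ case. Several of our tools are borrowed. First
order formulas like those of Section \ref{first-order} are familiar in physics
\cite{RSZ}, as is their recursive use \cite{HH}. Lemma \ref{fibre} is a
variant of results of Barlet \cite{Ba} and of Br\"uning and Seeley \cite{BS}.
The passage from first order to all orders is the $T^1$-lifting principle of
Ran and Kawamata \cite{R,K}. The embedding of marginal fields imitates Wang's
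argument for metrics with parallel spinors \cite{Wa}, and the persistence of
ground states is a form of Witten's conjugation argument \cite{Wi}.

\section{Preliminaries}\label{prelim}

\subsection{Neveu-Schwarz and Ramond sectors}

Let $\Gamma_L$ and $\Gamma_R$ be finite abelian groups, each with a
$U(1)$-valued abelian $3$-cocycle (cf.\ \cite{DL}) and with an element $v$ of
order two whose braiding with itself is $-1$. We normalize the cocycles so that
the associator is trivial when its first two arguments lie in $\{0,v\}$. The
elements of $\Gamma=\Gamma_L\times\Gamma_R$ are called {\it sectors}.

Given $n$ sectors, the product cocycle determines a flat Hermitian line bundle
on the space of $n$ distinct points of $\C$. It also determines isomorphisms of
these bundles for permuting the points, and for replacing a cluster of points
by one point which carries the sum of their sectors. We use these isomorphisms
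without mention. A point of sector $0$ has no effect on the bundle.

The monodromy of $v$ around an element of $\Gamma_L$ is $1$ or $-1$, and we
call the element {\it Neveu-Schwarz} or {\it Ramond} accordingly. The same
terms are used for $\Gamma_R$. Since we take the product cocycle, left and
right fermion parities are counted separately. Thus a field of sector $(v,0)$
commutes with a field of sector $(0,v)$. Every statement below has a {\it
mirror}, obtained by exchanging left with right and $z$ with $\bar z$.

\subsection{Tame functions and finite parts}

Consider a complex manifold with a normal crossings divisor, given locally by
$q_1\cdots q_r=0$. A {\it monomial} is a product
\[
\prod_j q_j^{a_j}\bar q_j^{\,b_j}(\log|q_j|)^{k_j},\qquad
a_j,b_j\in\mathbb{R},\quad k_j\in\mathbb{N},
\]
and its {\it degree} in $q_j$ is $a_j+b_j$. Let $f$ be a section of a flat
Hermitian line bundle on the complement of the divisor, with coefficients in a
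finite-dimensional vector space. In a flat frame it is a multivalued function.
We call $f$ {\it tame} if every point has a neighborhood and a constant $C$
with the following property. For every $K$, the function $f$ is a finite sum of
terms $mg$ on this neighborhood, where $g$ is of class $C^K$ across the divisor,
and $m$ is a monomial with the monodromy of $f$ whose degrees are at least
$-C$. By Taylor's theorem, a tame function has an asymptotic expansion in each
$q_j$, and the expansion may be differentiated term by term.

We denote by $\C[n]$ the Fulton-MacPherson space \cite{FM}, which is obtained
from $\C^n$ by blowing up the diagonals. Its boundary is a normal crossings
divisor with one component for each set of at least two colliding points.

Let $d\mu$ be Lebesgue measure on $\C$ divided by $\pi$. Let $F(w)$ be
single-valued on $\C\setminus\{z_1,\dots,z_n\}$ and tame on the Riemann sphere.
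Its integral over the region $|w-z_i|>\epsilon$, $|w|<1/\epsilon$ has an
expansion in the functions $\epsilon^a(\log\epsilon)^k$. The constant term is
the {\it finite part}, written $\fp F\,d\mu$. Polar coordinates give
\begin{equation}\label{monomial}
\fp w^a\bar w^{b}(\log|w|)^k\,d\mu=0 \qquad (a-b\in\Z).
\end{equation}

Let $r_z(F)$ be the coefficient of the monomial $(\bar w-\bar z)^{-1}$ in the
expansion of $F$ at $z$, and let $r_\infty(F)$ be the coefficient of
$\bar w^{-1}$ in its expansion at infinity. Stokes' theorem gives
\begin{equation}\label{stokes}
\fp \partial_wF\,d\mu=r_\infty(F)-\sum_i r_{z_i}(F).
\end{equation}
It also gives the effect of moving a cutoff. Displace the circle around $z$ by
$w\mapsto w+\eta f(w)$, with $f$ meromorphic at $z$. Then the finite part of
the derivative $\partial_\eta$ of the truncated integral, at $\eta=0$, is
\begin{equation}\label{move}
-r_z(fF).
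\end{equation}

\section{$N=(1,1)$ superconformal field theories}\label{theories}

In this section we describe a theory by its genus zero correlation functions,
as is done for full field algebras and full vertex algebras in \cite{HK,M}.
Fix a vector space
\[
H=\bigoplus_{\alpha\in\Gamma}\ \bigoplus_{h,\bar h\geq 0}H^\alpha_{h,\bar h},
\qquad \sum_{h+\bar h\leq\Delta}\dim H^\alpha_{h,\bar h}<\infty
\quad\mbox{for all $\alpha$ and $\Delta$},
\]
with $H^0_{0,0}=\C\one$. Write $\pi_{h,\bar h}$ for the projection to weight
$(h,\bar h)$. Let $A$ be a finite-dimensional commutative local $\C$-algebra,
and write $H_A=H\otimes A$, with the same notation for subspaces of $H$.

\begin{defn}\label{theory}
A {\it theory over $A$} consists of $A$-multilinear correlation functions
\[
Y_n(u_1,z_1;\dots;u_n,z_n)\in\prod_{h,\bar h}
\bigl(H^{\alpha_1+\dots+\alpha_n}_{h,\bar h}\bigr)_A,
\qquad u_i\in H_A^{\alpha_i},\quad n\geq0,
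\]
with values in the line bundles of Section \ref{prelim}, and of $A$-linear
operators $P,\bar P,N$ which preserve sectors and raise weights by $(1,0)$,
$(0,1)$ and $(0,0)$. Put $L(0)=h+N$ and $\bar L(0)=\bar h+N$ in weight
$(h,\bar h)$. We require that $N$ vanish modulo the maximal ideal of $A$, and
that the following conditions and their mirrors hold in each component.
\begin{enumerate}
\item[(Y1)] $Y_n$ is invariant under permutations, an argument $\one$ may be
omitted, $Y_0=\one$, and $Y_1(u,0)=u$.
\item[(Y2)] $\partial_{z_i}Y_n=Y_n(\dots Pu_i\dots)$ and
$\sum_i\partial_{z_i}Y_n=PY_n$.
\item[(Y3)] $\sum_iz_i\partial_{z_i}Y_n+\sum_iY_n(\dots L(0)u_i\dots)=L(0)Y_n$.
\item[(Y4)] $Y_n$ is tame on $\C[n]$.
\item[(Y5)] Let $2\leq k\leq n$, and let $z_i=z_0+\lambda x_i$ for $i\leq k$,
where the $x_i$ are distinct and $z_0,z_{k+1},\dots,z_n$ are distinct. As
$\lambda\downarrow0$, the asymptotic expansion of $Y_n$ is
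\[
\sum_{h,\bar h}Y_{n-k+1}\bigl(\pi_{h,\bar h}
Y_k(u_1,\lambda x_1;\dots;u_k,\lambda x_k),z_0;
u_{k+1},z_{k+1};\dots;u_n,z_n\bigr).
\]
\end{enumerate}
\end{defn}

The nilpotent operator $N$ is the matrix of anomalous dimensions. By (Y3),
each term in (Y5) is a power of $\lambda$ times a polynomial in $\log\lambda$.
For rational theories over $\C$, condition (Y4) expresses the regularity of the
singularities of conformal blocks; cf.\ \cite{NT}.

Write $Y(a,w)u=Y_2(a,w;u,0)$. By (Y1) and (Y2),
\begin{equation}\label{skew}
Y(a,w)u=e^{wP+\bar w\bar P}\,Y(u,-w)a .
\end{equation}
Let $a(m,n)$ be the component of $Y(a,1)$ which lowers weights by $(m,n)$. If
$a$ has weight $(h,\bar h)$, then (Y3) gives
\[
Y(a,w)=\sum_{m,n}a(m,n)\,w^{-m-h}\bar w^{-n-\bar h}
+\mbox{terms divisible by $\log|w|$},
\]
and each component is a finite sum of monomials.

Let $\varphi\in (H^0_{1,1})_A$, and let
$F(w)=Y_{n+1}(\varphi,w;u_1,z_1;\dots;u_n,z_n)$. By (Y5), the expansion of $F$
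at $z_i$ is obtained by replacing $u_i$ with $Y(\varphi,w-z_i)u_i$. By (Y2),
(Y3) and (Y5), its expansion at infinity is $Y(\varphi,w)Y_n$. Therefore
\begin{equation}\label{residues}
r_{z_i}\bigl((w-z_i)^{m+1}F\bigr)=Y_n(\dots\varphi(m,0)u_i\dots),\qquad
r_\infty(w^{m+1}F)=\varphi(m,0)Y_n .
\end{equation}

\begin{defn}\label{super}
Let $G\in H^{(v,0)}_{3/2,0}$ and $\bar G\in H^{(0,v)}_{0,3/2}$. A theory over
$A$ is an {\it $N=(1,1)$ theory} with central charges $c,\bar c>0$ if the
following conditions and their mirrors hold. First, $\bar PG=NG=0$, so that
\[
Y(G,z)=\sum_rG(r)z^{-r-3/2},
\]
where $r\in\Z+\hf$ on left Neveu-Schwarz sectors and $r\in\Z$ on left Ramond
sectors. Second, there are operators $L(m)$, with $L(-1)=P$ and with $L(0)$ as
above, such that
\begin{equation}\label{NS}
\{G(r),G(s)\}=2L(r+s)+\frac c3\Bigl(r^2-\frac14\Bigr)\delta_{r+s,0}.
\end{equation}
\end{defn}

The other Neveu-Schwarz and Ramond relations follow. Indeed, fix $p$ and put
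$g(r)=[L(p-r),G(r)]$. The Jacobi identity gives $g(r)+g(s)+g(p-r-s)=0$, so $g$
is a multiple of $r-p/3$. Its values at $r=p$ and $r=p+1$ are known from (Y2)
and (Y3), and they force $[L(m),G(r)]=(m/2-r)G(m+r)$. The Virasoro relations
then follow from (\ref{NS}).

Let $a$ have left sector $0$ or $v$. The function $Y_3(G,z;a,w;u,0)$ is
holomorphic in $z$, and (Y5) gives its expansions at $0$, $w$ and $\infty$. The
residue theorem yields the usual formula
\begin{equation}\label{bracket}
G(r)Y(a,w)\mp Y(a,w)G(r)=\sum_{j\geq0}\binom{r+\frac12}{j}w^{r+\frac12-j}\,
Y(G(j-\hf)a,w),
\end{equation}
with the upper sign for left sector $0$ and the lower sign for left sector $v$.
By (\ref{skew}), $Y(G,z)\bar G$ contains no negative power of $z$. Hence the
$G(r)$ commute with the $\bar G(s)$, and therefore with $N$.

\begin{defn}\label{spinors}
An $N=(1,1)$ theory over $\C$ is {\it positive} if the following conditions and
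their mirrors hold.
\begin{enumerate}
\item[(P1)] In left Ramond sectors $h\geq c/24$, and $G(0)$ annihilates the
vectors with $h=c/24$.
\item[(P2)] In left Neveu-Schwarz sectors $G(-\hf)$ annihilates the vectors
with $h=0$.
\end{enumerate}
It has {\it no free fermions} if $H^{(v,0)}_{1/2,0}=H^{(0,v)}_{0,1/2}=0$. It
has {\it parallel spinors} if there are a Ramond element $\sigma\in\Gamma_L$
and vectors $\Sigma\in H^{(\sigma,0)}_{c/24,0}$ and
$\Sigma'\in H^{(-\sigma,0)}_{c/24,0}$ such that
\begin{equation}\label{pairing}
\pi_{0,0}\,Y(\Sigma,1)\Sigma'=\one ,
\end{equation}
and if there are also vectors $\bar\Sigma,\bar\Sigma'$ with the mirror
property.
\end{defn}

In a unitary theory $G(r)$ is adjoint to $G(-r)$, so (\ref{NS}) implies
positivity. In that case one may take for $\Sigma'$ a multiple of the conjugate
of any nonzero $\Sigma$. We will need nothing else from unitarity.

With $\alpha$ and $\beta$ running over the Ramond elements, put
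\begin{align*}
\cT&=H^{(v,v)}_{1/2,1/2}, &
\cS&=\bigoplus_\alpha H^{(\alpha,0)}_{c/24,0},\\
\cF&=\bigoplus_\alpha H^{(\alpha,v)}_{c/24,1/2}, &
\cR&=\bigoplus_{\alpha,\beta}H^{(\alpha,\beta)}_{c/24,\bar c/24},
\end{align*}
and let $\bar\cS$ and $\bar\cF$ be the mirrors of $\cS$ and $\cF$. The {\it
marginal fields} are the vectors $G(-\hf)\bar G(-\hf)\Phi$ with $\Phi\in\cT$.
The condition on the sector of $\Phi$ says that they are even for both fermion
parities, i.e., that they survive the chiral GSO projections.

\begin{rema}
For a sigma model, $\cT$ corresponds to the infinitesimal Ricci-flat
deformations of the metric together with the harmonic $B$-fields. The spaces
$\cS$, $\cF$ and $\cR$ correspond to parallel spinors, harmonic vector-valued
spinors and harmonic forms.
\end{rema}

\section{Marginal deformations of $N=(1,1)$ theories}\label{results}

In this section we state the results. Propositions \ref{deform} and
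\ref{deform-super} are proved in Section \ref{analytic}, and Theorem
\ref{main} is proved in Section \ref{algebraic}.

\subsection{First order deformations over an Artin ring}\label{first-order}

A {\it first order deformation} of a theory over $A$ is a theory over
$A[\varepsilon]/(\varepsilon^2)$ with data $Y_n+\varepsilon\,\delta Y_n$,
$P+\varepsilon\,\delta P$, and so on. The vectors $\one,G,\bar G$ are kept
fixed.

\begin{prop}\label{deform}
Given a theory over $A$, let $\varphi\in(H^0_{1,1})_A$ satisfy $N\varphi=0$.
Then the formulas
\begin{gather}
\delta Y_n(u_1,z_1;\dots;u_n,z_n)
=\fp Y_{n+1}(\varphi,w;u_1,z_1;\dots;u_n,z_n)\,d\mu(w),\label{deltaY}\\
\delta P=-\varphi(-1,0),\qquad\delta\bar P=-\varphi(0,-1),\qquad
\delta N=-\varphi(0,0)\label{deltaP}
\end{gather}
define a first order deformation.
\end{prop}

\begin{prop}\label{deform-super}
Given an $N=(1,1)$ theory over $A$ with no free fermions, let $\Phi\in\cT_A$
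satisfy $N\Phi=0$. Put
\[
\psi=\bar G(-\hf)\Phi,\qquad\bar\psi=G(-\hf)\Phi,\qquad
\varphi=G(-\hf)\bar G(-\hf)\Phi .
\]
Then the first order deformation defined by $\varphi$ is an $N=(1,1)$ theory
with the same central charges, and in every sector
\begin{equation}\label{deltaG}
\begin{aligned}
\delta G(r)&=-\psi(r,0),&\qquad\delta L(m)&=-\varphi(m,0),\\
\delta\bar G(r)&=-\bar\psi(0,r),&\delta\bar L(m)&=-\varphi(0,m).
\end{aligned}
\end{equation}
\end{prop}

We denote this deformation by $\delta_\Phi$. It commutes with change of the
base ring.

\subsection{Deformations to all orders}\label{all-orders}

Let $\fm$ be the maximal ideal of $\C[[t]]=\C[[t_1,\dots,t_d]]$. By a theory
over $\C[[t]]$ we mean a compatible sequence of theories over the rings
$A_k=\C[[t]]/\fm^{k+1}$.

\begin{thm}\label{main}
Let $H$ be a positive $N=(1,1)$ theory over $\C$ with parallel spinors and no
free fermions, and let $\Phi_1,\dots,\Phi_d$ be a basis of $\cT$. There is a
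unique $N=(1,1)$ theory over $\C[[t_1,\dots,t_d]]$, with the same central
charges, which reduces to $H$ at $t=0$ and satisfies
\begin{equation}\label{flow}
\sum_it_i\frac{\partial Y_n}{\partial t_i}
=\sum_it_i\,\fp Y_{n+1}\bigl(G(-\hf)\bar G(-\hf)\Phi_i,w;\ \cdots\bigr)\,d\mu(w)
\end{equation}
for all $n$. Here the correlation functions and modes on the right are the
deformed ones. Moreover, the following statements and their mirrors hold to all
orders in $t$.
\begin{enumerate}
\item[(i)] $N=0$ on $\cT$, so that every marginal field keeps the weight
$(1,1)$.
\item[(ii)] $G(0)=0$ on $\cR$, $\cF$ and $\cS$.
\item[(iii)] The fields in $\cS$ are holomorphic, and the correlation functions
with all arguments in $\C G+\cS$ are independent of $t$.
\end{enumerate}
\end{thm}

\begin{rema}
On each line through the origin, (\ref{flow}) is the equation of conformal
perturbation theory: differentiation with respect to the coupling inserts the
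integral of the marginal field. Condition (Y3) says that the beta function
vanishes. By uniqueness, a symmetry of $H$ which fixes $G$, $\bar G$ and the
$\Phi_i$ is a symmetry of the whole family. This includes antilinear
symmetries, acting on the coefficients of power series.
\end{rema}

\section{Analytic proofs for first order deformations}\label{analytic}

We first study finite part integrals over degenerating surfaces, and then
deduce the two propositions.

\subsection{Integration along the fibers of a nodal family}

Let $\mathcal C\to B$ be a proper holomorphic family of nodal curves over a
polydisc, smooth off the divisor $q_1\cdots q_r=0$. Assume that the nodes have
local equations $xy=q_j$, with different $j$ for different nodes. Fix disjoint
sections which avoid the nodes. At the $i$-th section we take finite parts
using the circles $|\nu_iy_i|=\epsilon$, where $y_i$ is a holomorphic fiber
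coordinate vanishing on the section and $\nu_i$ is a product of integral
powers of the $q_j$. Let $F$ be a density along the fibers which is tame with
respect to the sections and the inverse image of the divisor. We assume that
its flat line bundle is pulled back from the base.

\begin{lem}\label{fibre}
{\rm(a)} The finite part of the integral of $F$ along the fibers is tame.

{\rm(b)} Suppose that $B$ is a disc and that the family is obtained from a
fixed, possibly disconnected, surface $X$ by sewing two coordinate discs by
$xy=q$. Then the expansion of this finite part in $q$ is found by expanding $F$
on $X$ and taking finite parts over $X$ term by term. At the two sewing points
the cutoffs are $|x|=\epsilon$ and $|y|=\epsilon|q|$.
\end{lem}

\begin{proof}
The assertions are local on $B$. For small $\rho$, divide each fiber into the
discs $|y_i|\leq\rho$, the necks $|x|,|y|\leq\rho$, and the remainder. The
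remainders form a smooth bundle of compact surfaces with boundary. Integration
over them preserves tameness and commutes with expansion.

On a disc, consider one term $mg$ of $F$, with $g$ of class $C^K$. Expand $g$
in $y_i,\bar y_i$ up to a fixed order $e>C$. The remainder is absolutely
integrable, and its integral is a monomial in the $q_j$ times a function of
class $C^{K-e}$. The finite part of the integral of a monomial in $y_i$ is a
polynomial in $\log|\nu_i|$. Since $K$ is arbitrary, both assertions hold for
the discs.

On a neck $xy=q$, write $F=f\,d\mu(x)/|x|^2$. This measure is unchanged when
$x$ is replaced by $y$, and we omit it below. We may treat one term at a time
and remove the monomials in the other $q_j$. Thus $f=m(x,y)g(x,y,s)$, where $s$
denotes the other coordinates on $B$. Fix a large integer $L$, and take $K$
large in terms of $L$ and $C$. Let $T_xf$ be the sum of the terms of degree
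less than $L$ in the expansion of $f$ in $x$, and define $T_yf$ similarly. The
operations $T_x$ and $T_y$ commute. The function $T_yf$ is defined for
$0<|x|\leq\rho$ and all $y\neq0$, and symmetrically for $T_xf$. We claim that
\begin{equation}\label{neck}
\int_{|q|/\rho\leq|x|\leq\rho}f
=\fp_{|x|\leq\rho}T_yf+\fp_{|y|\leq\rho}T_xf+E_0-E_1-E_2,
\end{equation}
where the integrals are over the curve $xy=q$, the cutoffs are those of (b),
and
\begin{gather*}
E_0=\int_{|q|/\rho\leq|x|\leq\rho}(1-T_x)(1-T_y)f,\\
E_1=\int_{|x|\leq|q|/\rho}(1-T_x)T_yf,\qquad
E_2=\int_{|y|\leq|q|/\rho}(1-T_y)T_xf .
\end{gather*}
To see this, substitute $f=T_xf+T_yf-T_xT_yf+(1-T_x)(1-T_y)f$ on the left. The
right side minus the left side is then the finite part of the integral of
$T_xT_yf$ over $\epsilon<|x|<1/\epsilon$. This vanishes by (\ref{monomial}).

Up to powers of logarithms, Taylor's theorem bounds the integrand of $E_0$ by
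$|x|^L|y|^L=|q|^L$. It bounds the integrand of $E_1$ by a finite sum of terms
$|x|^L|y|^a=|q|^a|x|^{L-a}$ with $a<L$, and symmetrically for $E_2$. Hence the
three integrals converge and are $O(|q|^{L-1})$. The same bounds hold after
applying at most $L$ of the operators $q\partial_q$, $\bar q\partial_{\bar q}$,
$\partial_s$, $\partial_{\bar s}$; the boundary terms which arise have the same
size. Thus each $E_j$, divided by a monomial of degree zero which accounts for
its monodromy, is of class $C^{L-2}$ across $q=0$.

In the first two terms on the right of (\ref{neck}), substitute $y=q/x$ and
$x=q/y$, respectively. By the argument for the discs, they are finite sums of
monomials in $q$ of degree at least $-C$, with coefficients of class $C^L$ in
$s$. These are exactly the terms of degree less than $L$ described in (b).
Since $L$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{deform}}

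\begin{proof}
Let $F(w)$ be a component of the integrand in (\ref{deltaY}). It is
single-valued in $w$ because $\varphi$ has sector $0$.

The map $\C[n+1]\to\C[n]$ which forgets $w$, completed by the section
$w=\infty$, is a family of nodal curves of the kind considered above. The
function $w-z_i$ has the form $\nu_iy_i$ near the $i$-th section. By (Y4), $F$
is tame away from $w=\infty$. Near that section, (Y3) and its mirror express
$F$ as a sum of monomials in $w$ times values of $Y_{n+1}$ at
$(1,z_1/w,\dots,z_n/w)$. This point of $\C[n+1]$ depends holomorphically on
$1/w$ and on the point of $\C[n]$, and the local equations of the boundary pull
back to units times products of $1/w$ and the $q_j$. So $F$ is tame there too.
Lemma \ref{fibre}(a) now gives (Y4) for $\delta Y_n$.

For (Y5), restrict to the disc $z_i=z_0+\lambda x_i$, $i\leq k$, which is
transverse to the boundary of $\C[n]$. Over this disc the family is sewn from
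two spheres, with $x=w-z_0$, $y=\lambda/x$ and $q=\lambda$. On the first sphere
$w$ stays away from the cluster, and (Y5) for $Y_{n+1}$ gives
\[
F\sim\sum_{h,\bar h}Y_{n-k+2}\bigl(\varphi,w;\ \pi_{h,\bar h}
Y_k(u_1,\lambda x_1;\dots),z_0;\ \dots\bigr).
\]
On the second sphere $w$ belongs to the cluster, and (Y5) gives
\[
F\sim\sum_{h,\bar h}Y_{n-k+1}\bigl(\pi_{h,\bar h}
Y_{k+1}(\varphi,x;u_1,\lambda x_1;\dots),z_0;\ \dots\bigr).
\]
The cutoffs of Lemma \ref{fibre}(b) are $|w-z_0|=\epsilon$ on the first sphere
and $|x|=1/\epsilon$ on the second. They are the cutoffs which define
$\delta Y_{n-k+1}$ and $\delta Y_k$. Therefore
\[
\delta Y_n\sim\sum_{h,\bar h}\Bigl(
\delta Y_{n-k+1}(\pi_{h,\bar h}Y_k,z_0;\dots)
+Y_{n-k+1}(\pi_{h,\bar h}\,\delta Y_k,z_0;\dots)\Bigr),
\]
which is the first order part of (Y5).

In (Y1), invariance under permutations is clear. An argument $\one$ may be
omitted because $F$ is smooth at the corresponding point. The equations
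$\delta Y_0=0$ and $\delta Y_1(u,0)=0$ follow from (\ref{monomial}).

By (\ref{move}), we have
$\partial_{z_i}\delta Y_n=\fp\partial_{z_i}F\,d\mu-r_{z_i}(F)$. Combining this
with (Y2) for $Y_{n+1}$, (\ref{stokes}) and (\ref{residues}), we obtain
\begin{align*}
\partial_{z_i}\delta Y_n&=\delta Y_n(\dots Pu_i\dots)
-Y_n(\dots\varphi(-1,0)u_i\dots),\\
\sum_i\partial_{z_i}\delta Y_n&=P\,\delta Y_n-\varphi(-1,0)Y_n .
\end{align*}
This is the first order part of (Y2). Finally, since $L(0)\varphi=\varphi$, the
point $w$ contributes the total derivative $\partial_w(wF)$ to (Y3) for
$Y_{n+1}$. The same three formulas give
\begin{align*}
\sum_iz_i\partial_{z_i}\delta Y_n&+\sum_i\delta Y_n(\dots L(0)u_i\dots)
-L(0)\,\delta Y_n\\
&=-r_\infty(wF)+\sum_ir_{z_i}\bigl((w-z_i)F\bigr)\\
&=\delta N\cdot Y_n-\sum_iY_n(\dots\delta N u_i\dots),
\end{align*}
which is the first order part of (Y3). The mirror identities are proved in the
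same way.
\end{proof}

\subsection{Proof of Proposition \ref{deform-super}}

\begin{proof}
There are no free fermions and no negative weights, so $G(r)$ and $\bar G(r)$
annihilate $\Phi$ for $r>0$. The operator $N$ annihilates $\psi$, $\bar\psi$
and $\varphi$. By (\ref{NS}), we have $G(r)\psi=0$ for $r>0$, and
\begin{equation}\label{multiplet}
G(-\hf)\varphi=P\psi,\qquad G(\hf)\varphi=\psi,\qquad
G(r)\varphi=0\quad(r>\hf).
\end{equation}
Formula (\ref{bracket}) and its mirror therefore give
\begin{gather}
\{G(r),\Phi(m,n)\}=\bar\psi(m+r,n),\qquad
\{\bar G(r),\Phi(m,n)\}=\psi(m,n+r),\label{GPhi}\\
\{G(r),\psi(m,n)\}=\varphi(m+r,n),\label{Gpsi}\\
[G(r),Y(\varphi,w)]=\partial_w\bigl(w^{r+1/2}\,Y(\psi,w)\bigr).\label{Gphi}
\end{gather}

By (\ref{skew}) and (\ref{multiplet}),
\[
Y(\varphi,w)G=e^{wP+\bar w\bar P}
\bigl(w^{-2}\psi-w^{-1}P\psi+\mbox{a power series in $w$}\bigr).
\]
The coefficients of $w^{-1}$ and of $w^{-1}\bar w^{-1}$ in this expression are
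zero. Thus $\delta\bar P\,G=\delta N\,G=0$, which is the first condition of
Definition \ref{super}.

We next compute $\delta Y(G,z)u$. Put $r_0=-\hf$ if the left sector of $u$ is
Neveu-Schwarz and $r_0=0$ if it is Ramond. Move the modes $G(r)$ with
$r\geq r_0$ to the right of $Y(\varphi,w)$ by means of (\ref{Gphi}). For
$|z|>|w|$, and hence everywhere by analytic continuation in $z$, this gives
\begin{multline*}
Y_3(G,z;\varphi,w;u,0)=\sum_{r<r_0}z^{-r-3/2}G(r)Y(\varphi,w)u\\
+\sum_{r\geq r_0}z^{-r-3/2}Y(\varphi,w)G(r)u
+\partial_w\Bigl(\frac{(w/z)^{r_0+1/2}}{z-w}\,Y(\psi,w)u\Bigr).
\end{multline*}
Each component of the two sums is a finite sum of monomials in $w$, and its
integral vanishes by (\ref{monomial}). Apply (\ref{stokes}) to the last term.
The point $w=z$ contributes nothing, since no negative power of
$\bar w-\bar z$ occurs there. The fraction expands as
$\sum_{r\geq r_0}w^{r+1/2}z^{-r-3/2}$ at $w=0$, and as
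$-\sum_{r<r_0}w^{r+1/2}z^{-r-3/2}$ at $w=\infty$. Hence
\[
\delta Y(G,z)u=-\sum_r\psi(r,0)u\,z^{-r-3/2},
\]
that is, $\delta G(r)=-\psi(r,0)$. Now (\ref{Gpsi}) gives
$\delta\{G(r),G(s)\}=-2\varphi(r+s,0)$. So (\ref{NS}) continues to hold with
the same $c$ if we put $\delta L(m)=-\varphi(m,0)$. For $m=-1$ and $m=0$ this
agrees with (\ref{deltaP}). The mirror argument completes the proof.
\end{proof}

\section{Algebraic proof of exact marginality}\label{algebraic}

Throughout this section $H$ satisfies the hypotheses of Theorem \ref{main}. By
a {\it deformation} of $H$ we mean an $N=(1,1)$ theory over some $A$ which
reduces to $H$ modulo the maximal ideal.

\subsection{Multiplication by a parallel spinor}

Let $u\in (H^{(v,\beta)}_{1/2,\bar h})_A$, with $\beta$ and $\bar h$ arbitrary.
Define
\[
I(u)=\bigl(\pi_{c/24,\bar h}\,Y(\Sigma,1)u,\ \
\pi_{c/24,\bar h}\,Y(\Sigma',1)u\bigr),
\]
and let $\bar I$ be the mirror map. In particular we obtain maps
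\[
I:\cT_A\longrightarrow\cF_A\oplus\cF_A,\qquad
\bar I:\cF_A\longrightarrow\cR_A\oplus\cR_A .
\]

\begin{lem}\label{injective}
In every deformation of $H$, the maps $I$ and $\bar I$ are injective.
\end{lem}

\begin{proof}
A map of free $A$-modules of finite rank is injective if its reduction is. So
we may take $A=\C$, and by symmetry it is enough to treat $I$. By the mirror of
(P2), the fields $\Sigma$ and $\Sigma'$ are holomorphic. By (P1), the exponents
of $z$ in $Y(\Sigma,z)u$ and $Y(\Sigma',z)u$ are at least $-\hf$. They lie in
$\Z+\hf$, because $\pm\sigma$ is Ramond and $u$ has left sector $v$. Thus if
$I(u)=0$, all these exponents are at least $\hf$.

Assume this, and consider
\[
f(z_1,z_2)=(z_1-z_2)^{c/12}\,\pi_{1/2,\bar h}\,
Y_3(\Sigma,z_1;\Sigma',z_2;u,0).
\]
This is a multivalued holomorphic function with unitary scalar monodromy, and
by (Y3) it is homogeneous of degree zero. For any norm on its
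finite-dimensional space of values, $\|f\|$ is therefore a single-valued
subharmonic function of $x=z_2/z_1\in\C\setminus\{0,1\}$. By (Y5) and our
assumption, it tends to $0$ as $x\to0$ and as $x\to\infty$. By (Y5) and
(\ref{pairing}), it tends to $\|u\|$ as $x\to1$. In particular it is bounded
near $x=1$, so it extends subharmonically to that point. The maximum principle
gives $f=0$, and hence $u=0$.
\end{proof}

\subsection{Persistence of the Ramond ground states}

Call a deformation of $H$ {\it special} if the following conditions and their
mirrors hold:
\begin{equation}\label{special}
G(0)\cR_A=0,\qquad G(0)\cS_A=0,\qquad\bar G(-\hf)\cS_A=0 .
\end{equation}
The theory $H$ itself is special because it is positive.

\begin{lem}\label{marginal}
In a special deformation, $G(0)\cF_A=0$, $\bar G(0)\bar\cF_A=0$ and
$N\cT_A=0$.
\end{lem}

\begin{proof}
The operators $G(r)$ with $r\geq-\hf$ annihilate $\bar\Sigma$ and
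$\bar\Sigma'$. For $r=-\hf$ this is the mirror of (\ref{special}), and for
$r>0$ it holds because there are no negative weights. By (\ref{bracket}),
$\bar I$ commutes with $G(0)$. For $u\in\cF_A$ we thus have
\[
\bar I(G(0)u)=G(0)\bar I(u)=0 .
\]
Since $G(0)u\in\cF_A$, Lemma \ref{injective} gives $G(0)u=0$. The second
assertion is the mirror of this one.

On $\cF_A$ we now have $N=L(0)-c/24=G(0)^2=0$. By the mirror of the preceding
argument, $Y(\Sigma,1)$ and $Y(\Sigma',1)$ commute with all the $\bar G(r)$,
and hence with $\bar L(0)$. On both $\cT_A$ and $\cF_A$ this operator is
$\hf+N$. So $I(N\Phi)=NI(\Phi)=0$ for $\Phi\in\cT_A$, and Lemma
\ref{injective} gives $N\Phi=0$.
\end{proof}

Proposition \ref{deform-super} therefore applies to a special deformation and
any $\Phi\in\cT_A$.

\begin{lem}\label{persist}
The first order deformation $\delta_\Phi$ of a special deformation is special.
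\end{lem}

\begin{proof}
We must show that the variations of the three operators in (\ref{special})
vanish on the indicated spaces. We use (\ref{deltaG}) and (\ref{GPhi}).

On $\cR_A$ we have
\[
\delta G(0)=-\psi(0,0)=-\{\bar G(0),\Phi(0,0)\}.
\]
This is zero because $\Phi(0,0)$ preserves $\cR_A$ and $\bar G(0)$ annihilates
it.

On $\cS_A$ we have
\[
\delta G(0)=-\psi(0,0)=-\{\bar G(-\hf),\Phi(0,\hf)\}.
\]
Here $\bar G(-\hf)$ annihilates $\cS_A$ by (\ref{special}), and $\Phi(0,\hf)$
annihilates it because there are no negative weights.

On $\cS_A$ we also have
\[
\delta\bar G(-\hf)=-\bar\psi(0,-\hf)=-\{G(0),\Phi(0,-\hf)\}.
\]
The operator $\Phi(0,-\hf)$ maps $\cS_A$ into $\cF_A$. The operator $G(0)$
annihilates the first of these spaces by (\ref{special}), and the second by
Lemma \ref{marginal}. The mirror conditions follow by symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{induction}

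\begin{proof}
Choose a homogeneous basis of $H$, and let $\mathcal Y$ stand for the
collection of all matrix coefficients of the $Y_n$, $P$, $\bar P$ and $N$. Put
$E=\sum_it_i\partial/\partial t_i$ and $\delta_i=\delta_{\Phi_i}$. We construct
by induction on $k$ a special deformation $\mathcal Y$ over $A_k$ such that
\begin{equation}\label{euler}
E\mathcal Y=\sum_it_i\,\delta_i\mathcal Y .
\end{equation}
For $k=0$ we take $H$.

Suppose that $\mathcal Y$ has been constructed over $A_k$. Let $M$ be the
$A_k$-module $\fm/\fm^{k+2}$, and make $A_k\oplus M$ into an algebra with
$M^2=0$. By Lemmas \ref{marginal} and \ref{persist}, each
$\delta_i\mathcal Y$ is defined and gives a special first order deformation.
The conditions for this are $A_k$-linear in the first order part. Hence
\begin{equation}\label{pair}
\Bigl(\mathcal Y,\ \sum_it_i\,\delta_i\mathcal Y\Bigr)
\end{equation}
is a special deformation over $A_k\oplus M$.

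The map $A_{k+1}\to A_k\oplus M$ given by $f\mapsto(f\bmod\fm^{k+1},Ef)$ is an
algebra homomorphism because $E$ is a derivation. It is injective because $E$
acts in degree $k+1$ as multiplication by $k+1$. Define $\mathcal Y'$ over
$A_{k+1}$ by adding to $\mathcal Y$ the part of degree $k+1$ of
$\sum_it_i\delta_i\mathcal Y$, divided by $k+1$. By (\ref{euler}), the image of
$\mathcal Y'$ is (\ref{pair}). Tameness, the asymptotic expansions (Y5) and the
remaining identities can all be checked after an injective change of the base
ring. So $\mathcal Y'$ is a special deformation over $A_{k+1}$. It satisfies
(\ref{euler}), since $t_i\delta_i\mathcal Y'$ depends only on the reduction
$\mathcal Y$. This completes the induction.

Equation (\ref{flow}) determines the terms of each degree in the $Y_n$ from
those of lower degree, and the $Y_n$ determine $P$, $\bar P$ and $N$ through
(\ref{NS}). This proves uniqueness. Statements (i) and (ii) follow from
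(\ref{special}) and Lemma \ref{marginal}.

It remains to prove (iii). In a special deformation, $\bar P=\bar G(-\hf)^2$
and $N=G(0)^2$ annihilate $\cS_A$. Let $u_1,\dots,u_n\in\C G+\cS$. Then $Y_n$
is holomorphic by the mirror of (Y2). By the mirror of (Y3), its only nonzero
components have $\bar h=0$. Let $F$ be such a component of the integrand in
(\ref{deltaY}). It is holomorphic in the $z_i$. It is also holomorphic in $w$,
because the image of $\bar P$ has no component with $\bar h=0$. The mirror of
(Y3) now reads $F=NF$, and $N$ is nilpotent. Thus $F=0$, and (\ref{flow}) shows
that $Y_n$ is independent of $t$.
\end{proof}

\section{Families of theories of exceptional holonomy}\label{holonomy}

In the description of Shatashvili and Vafa \cite{SV}, a theory of holonomy
$\mathrm{Spin}(7)$ has $c=\bar c=12$, and each of its chiral algebras contains
an Ising model. The Ising field of weight $\hf=c/24$ is a Ramond ground state,
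and it represents the parallel spinor. Accordingly, by a {\it
$\mathrm{Spin}(7)$ theory} we mean a positive $N=(1,1)$ theory with
$c=\bar c=12$ which has parallel spinors and no free fermions.

For holonomy $G_2$ one has $c=\bar c=21/2$, and the spinor is the field of
weight $7/16=c/24$ in a tricritical Ising model. Because the dimension is odd,
the Ramond sectors have nonabelian statistics. The statistics become abelian
in the product of two copies of the theory. We therefore define a {\it $G_2$
theory} to be an $N=(1,1)$ theory $B$ with $c=\bar c=21/2$ and with sectors in
$\{0,v\}^2$, such that the graded tensor product $B\otimes B$ is the sum of
these four sectors in a positive theory $H$ with parallel spinors and no free
fermions.

\begin{cor}\label{SVcor}
Every $\mathrm{Spin}(7)$ theory and every $G_2$ theory has an $N=(1,1)$
deformation over $\C[[t_1,\dots,t_d]]$, with $d=\dim\cT$, which satisfies
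{\rm(\ref{flow})}. In it every marginal field keeps the weight $(1,1)$.
\end{cor}

\begin{proof}
The first case is contained in Theorem \ref{main}. In the second, choose the
basis of $\cT$ for $H$ so that it begins with vectors $\Phi_i\otimes\one$,
where the $\Phi_i$ are a basis of $\cT$ for $B$, and set the other couplings
equal to zero. Suppose that the deformation $B_t$ of $B$ has been constructed
over $A_k$, and that the deformation of $H$ restricts to $B_t\otimes B$.
Theorem \ref{main}(i) then shows that $N\Phi_i=0$ in $B_t$. So Proposition
\ref{deform-super} and the construction of Section \ref{induction} extend
$B_t$ to $A_{k+1}$. The marginal fields belong to the first factor, so
(\ref{deltaY}) varies only the first factor of the correlation functions of
$B_t\otimes B$. The assumption therefore holds over $A_{k+1}$ as well.
\end{proof}

\begin{rema}
The extended superconformal currents of \cite{SV} arise from operator products
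of the spinors and the supercurrent. Theorem \ref{main}(iii) shows that these
products are not deformed, so the holonomy algebra is the same along the whole
family.
\end{rema}

\begin{rema}
In an $N=(2,2)$ theory of Calabi-Yau type, the operators of spectral flow by
$\pm\hf$ are parallel spinors. Theorem \ref{main} then recovers the statement
of Dixon \cite{D}, for complex structure and K\"ahler deformations together.
\end{rema}

\section{Deformations in higher genus}\label{genus}

Assume that $c=\bar c$. Let $\Lambda\subset\Gamma$ be a subgroup on which the
cocycle has been trivialized, such as that of a diagonal GSO projection, and
put $W=\bigoplus_{\alpha\in\Lambda}H^\alpha$. Fix a symmetric bilinear form on
$W$ for which the weight spaces are nondegenerate and mutually orthogonal. Let
$\{e_k\}$ and $\{e^k\}$ be homogeneous dual bases.

Let $X$ be a compact Riemann surface with marked points $p_i$ and local
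coordinates $y_i$ at these points. An {\it extension of $W_A$ to all genera}
assigns to $X$ an $A$-multilinear amplitude $Z(X;u_1,\dots,u_n)$, for
$u_i\in W_A$. Its values lie in the tensor product of $A$ with the real
determinant line of central charge $c$, which depends only on the underlying
surface; cf.\ \cite{S}. The conditions are the following.
\begin{enumerate}
\item[(Z1)] $Z$ is invariant under isomorphisms and permutations, is
multiplicative under disjoint unions, and is unchanged by inserting $\one$. It
is tame on versal families of stable curves with holomorphically varying local
coordinates.
\item[(Z2)] On the sphere, with coordinates $1/w$ at infinity and $w-z_i$ at
$z_i$, the amplitude is $(u_0,Y_n(u_1,z_1;\dots;u_n,z_n))$.
\item[(Z3)] For $m\in\Z$, the infinitesimal change of $(X,p_i,y_i)$ given by
the vector field $y_i^{m+1}\partial/\partial y_i$, lifted in the standard way
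to the determinant line, acts on $Z$ as $L(m)$ acts on $u_i$. The sign is that
of (Y2) for $m=-1$. The mirror condition also holds.
\item[(Z4)] Let $X_q$ be obtained from $X$ by sewing the coordinate discs at
two further points by $xy=q$. Then, as $q\to0$,
\[
Z(X_q;u_1,\dots,u_n)\sim\sum_kZ(X;u_1,\dots,u_n,e_k,e^k),
\]
where on the right the two further points carry the coordinates $x$ and $y/q$.
\end{enumerate}
For $m\geq0$, condition (Z3) is the infinitesimal form of the change of
variables formula \cite{H,B}. Condition (Z1) includes modular invariance.

\begin{thm}
In the situation of Theorem \ref{main}, every extension of $W$ to all genera at
$t=0$ is the reduction of an extension to all genera of the deformed theory
over $\C[[t_1,\dots,t_d]]$.
\end{thm}

\begin{proof}
Suppose that a special deformation over $A$ has an extension $Z$, and let
$\varphi$ be as in Proposition \ref{deform-super}. By (\ref{multiplet}),
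$L(1)\varphi=G(\hf)^2\varphi=0$. Together with the mirror statement, this shows
that $\varphi$ is primary of weight $(1,1)$. By (Z3), inserting $\varphi$ at a
variable point with coordinate $w$ defines a density
\[
F=Z(X;\varphi,u_1,\dots,u_n)\,d\mu(w)
\]
on $X\setminus\{p_1,\dots,p_n\}$ which does not depend on the choice of $w$.
Let $\delta Z$ be the finite part of its integral, with cutoffs
$|y_i|=\epsilon$.

Tameness of $\delta Z$ follows from Lemma \ref{fibre}(a), and the rest of (Z1)
is immediate. Condition (Z2) holds because the cutoffs agree with those in
(\ref{deltaY}). By (Z2)--(Z4), the expansion of $F$ at $p_i$ is obtained by
replacing $u_i$ with $Y(\varphi,y_i)u_i$. The variation in (Z3) leaves the
surface outside a small disc around $p_i$ unchanged, and moves the cutoff
circle with velocity $y_i^{m+1}$. By (\ref{move}), its effect on $\delta Z$ is
\[
\delta Z(X;\dots L(m)u_i\dots)-Z(X;\dots\varphi(m,0)u_i\dots).
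\]
In view of (\ref{deltaG}), this is the first order part of (Z3). For (Z4),
apply Lemma \ref{fibre}(b) to the expansion of $F$ given by (Z4) for $Z$. The
cutoffs in that lemma are $|x|=\epsilon$ and $|y/q|=\epsilon$, which are the
ones that define $\delta Z$ on the right side of (Z4).

Thus $Z+\varepsilon\,\delta Z$ extends the first order deformation
$\delta_\Phi$. We may now include the amplitudes among the data $\mathcal Y$ in
Section \ref{induction}, and the induction given there applies without change.
\end{proof}

\begin{thebibliography}{dBNS}

\bibitem[Ba]{Ba} D. Barlet, D\'eveloppement asymptotique des fonctions obtenues
par int\'egration sur les fibres, {\it Invent. Math.} {\bf 68} (1982),
129--174.

\bibitem[B]{B} K. Barron, Superconformal change of variables for $N=1$
Neveu-Schwarz vertex operator superalgebras, {\it J. Algebra} {\bf 277} (2004),
717--764.

\bibitem[BRW]{BRW} K. Becker, D. Robbins and E. Witten, The $\alpha'$ expansion
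on a compact manifold of exceptional holonomy, {\it J. High Energy Phys.}
(2014), no.~6, 051.

\bibitem[BS]{BS} J. Br\"uning and R. Seeley, Regular singular asymptotics,
{\it Adv. Math.} {\bf 58} (1985), 133--148.

\bibitem[dBNS]{dBNS} J. de Boer, A. Naqvi and A. Shomer, The topological $G_2$
string, {\it Adv. Theor. Math. Phys.} {\bf 12} (2008), 243--318.

\bibitem[D]{D} L. Dixon, Some world-sheet properties of superstring
compactifications, on orbifolds and otherwise, in: {\it Superstrings, Unified
Theories and Cosmology 1987}, World Scientific, 1988.

\bibitem[DL]{DL} C. Dong and J. Lepowsky, {\it Generalized Vertex Algebras and
Relative Vertex Operators}, Progr. Math. {\bf 112}, Birkh\"auser, 1993.

\bibitem[FM]{FM} W. Fulton and R. MacPherson, A compactification of
configuration spaces, {\it Ann. of Math.} {\bf 139} (1994), 183--225.

\bibitem[HH]{HH} J. Holland and S. Hollands, Recursive construction of operator
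product expansion coefficients, {\it Comm. Math. Phys.} {\bf 336} (2015),
1555--1606.

\bibitem[H]{H} Y.-Z. Huang, {\it Two-Dimensional Conformal Geometry and Vertex
Operator Algebras}, Progr. Math. {\bf 148}, Birkh\"auser, 1997.

\bibitem[HK]{HK} Y.-Z. Huang and L. Kong, Full field algebras, {\it Comm. Math.
Phys.} {\bf 272} (2007), 345--396.

\bibitem[J]{J} D. Joyce, {\it Compact Manifolds with Special Holonomy}, Oxford
Univ. Press, 2000.

\bibitem[K]{K} Y. Kawamata, Unobstructed deformations: a remark on a paper of
Z. Ran, {\it J. Algebraic Geom.} {\bf 1} (1992), 183--190.

\bibitem[M]{M} Y. Moriwaki, Two-dimensional conformal field theory, full vertex
algebra and current-current deformation, {\it Adv. Math.} {\bf 427} (2023),
109125.

\bibitem[NT]{NT} K. Nagatomo and A. Tsuchiya, Conformal field theories
associated to regular chiral vertex operator algebras I: theories over the
projective line, {\it Duke Math. J.} {\bf 128} (2005), 393--471.

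\bibitem[R]{R} Z. Ran, Deformations of manifolds with torsion or negative
canonical bundle, {\it J. Algebraic Geom.} {\bf 1} (1992), 279--291.

\bibitem[RSZ]{RSZ} K. Ranganathan, H. Sonoda and B. Zwiebach, Connections on
the state-space over conformal field theories, {\it Nuclear Phys. B} {\bf 414}
(1994), 405--460.

\bibitem[S]{S} G. Segal, The definition of conformal field theory, in:
{\it Topology, Geometry and Quantum Field Theory}, London Math. Soc. Lecture
Note Ser. {\bf 308}, Cambridge Univ. Press, 2004, 421--577.

\bibitem[SV]{SV} S. Shatashvili and C. Vafa, Superstrings and manifolds of
exceptional holonomy, {\it Selecta Math. (N.S.)} {\bf 1} (1995), 347--381.

\bibitem[Wa]{Wa} M. Wang, Preserving parallel spinors under metric
deformations, {\it Indiana Univ. Math. J.} {\bf 40} (1991), 815--844.

\bibitem[Wi]{Wi} E. Witten, Constraints on supersymmetry breaking, {\it Nuclear
Phys. B} {\bf 202} (1982), 253--316.

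\end{thebibliography}

\end{document}
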